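\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{{\rm e}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
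\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\title[Nonlinear eigenvalues and analytic hypoellipticity]{Nonlinear eigenvalues of Schr\"odinger operators and analytic hypoellipticity on tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Helffer, Robert and Wang that the pencil $-\Delta+(P-\la)^2$ in $L^2(\R^d)$ has eigenvalues for every real elliptic polynomial $P$ of degree $m\ge2$, in every dimension. Their number in a disc of radius $r$ is of exact order $r^{d+d/m}$. The same method proves Treves' conjecture for the operators $\Delta_x+\sum a_{jk}(x)\partial_{t_j}\partial_{t_k}$ with non-degenerate double characteristics: they are analytic hypoelliptic if and only if the characteristic manifold is symplectic. Both results come from a determinant which depends holomorphically on a complex weight and can be evaluated when the weight is unimodular. As applications we characterise the convex tubes of finite type with analytic hypoelliptic Kohn Laplacian and find the Gevrey threshold of a family of sums of squares.
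\end{abstract}

\maketitle

\section{Introduction}

Eigenvalues of the quadratic pencil
\begin{equation}\label{pencil}
L_P(\la)=-\Delta+(P-\la)^2,\qquad \la\in\C,
\end{equation}
in $L^2(\R^d)$, with a real polynomial $P$, are the numbers $\la$ for which $L_P(\la)$ has a non-trivial kernel. They give the modes of the critically damped wave equation $u_{tt}+2Pu_t+P^2u=\Delta u$. They have been studied mainly because, for homogeneous $P$, each of them produces non-analytic null solutions of
\begin{equation}\label{model}
\Delta_x+(\partial_y-P(x)\partial_t)^2,
\end{equation}
see \cite{Helffer,PR,HH,Christ91,CHL,HRW}. No eigenvalue is real, and their existence is not obvious.

For $d=1$ and $P=x^m$, $m\ge 2$, existence is due to Pham The Lai and Robert \cite{PR} and to Christ \cite{Christ91}. Chanillo, Helffer and Laptev \cite{CHL} treated $d=2,3$ for large degrees. Helffer, Robert and Wang \cite{HRW} treated elliptic polynomials for even $d$ and conjectured that eigenvalues exist for all elliptic $P$ of degree $m\geq2$ in every dimension. Their proof expands a trace as $\la\to-\infty$, and the leading coefficient vanishes when $d$ is odd. Aboud and Robert \cite{AR} obtained a partial answer from subsequent coefficients. They checked that these do not vanish in low odd dimensions, in part under convexity assumptions or numerically. To our knowledge the conjecture has remained open for odd $d\geq 5$.

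The operator \eqref{model} is a model for a conjecture of Treves \cite{Treves}. Consider a second order operator with analytic coefficients whose principal symbol vanishes exactly to second order on a manifold $\Sigma$. If $\Sigma$ is symplectic, then hypoellipticity with loss of one derivative implies analytic hypoellipticity \cite{Treves,Tartakoff,Met81}. The conjecture says that analytic hypoellipticity fails whenever $\Sigma$ contains a \emph{Treves curve}, that is, a regular curve whose tangent is everywhere symplectically orthogonal to $T\Sigma$. The closest results are those of M\'etivier \cite{Met80}, under a constant rank hypothesis, and of Christ \cite{Christ94}, for two vector fields in $\R^3$. (A later version of the conjecture involves a stratification of $\Sigma$. Its sufficiency part was disproved in \cite{ABM}.)

In this paper we prove the conjecture of Helffer, Robert and Wang, together with the exact order of growth of the counting function, see Theorem~\ref{thm:HRW}. We also prove Treves' conjecture for operators of tube type,
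\begin{equation}\label{tube}
\cL=\Delta_x+\sum_{j,k=1}^N a_{jk}(x)\partial_{t_j}\partial_{t_k},
\end{equation}
in all dimensions and with no assumption of homogeneity or constant rank, see Theorem~\ref{thm:Treves}. The translation invariance in $t$ is essential for our argument, and we do not settle Treves' conjecture without it.

Our argument resembles the approach of Gerhat and Siegl \cite{GS} to Schr\"odinger operators in weighted spaces, which builds on \cite{AH} and on the conjugation method of \cite{CT}. They show that coercivity survives conjugation by complex powers of an admissible weight. The conjugated operators then form a holomorphic family on a fixed form domain, and one embedding determines the Schatten class of all their resolvents. Spectral data are read off where the weight is unimodular and are transported by the identity theorem, see \cite[Thm.~2.9, 2.11]{GS}. The pencil \eqref{pencil} is a family of this kind, since it arises from $-\Delta_x-(\partial_y-\ii P)^2$ by conjugation with $\e^{\ii\la y}$. Our potentials are sectorial, so the multiplier in the generalised coercivity of \cite{AH,GS} can be taken to be zero.

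In \cite{GS} this scheme shows that eigenvalues do not move. Here we show that eigenvalues must appear. A Schatten bound controls a determinant for complex $\la$. For real $\la$ the weight is unimodular, the operator is self-adjoint, and Weyl's law evaluates the determinant. This works also when $\la$ lies in the range of $P$, where the pencil is not elliptic with parameter. In the absence of eigenvalues the result would be analytic in $\la$.

Two one-dimensional examples illustrate this. Up to a factor and an analytic term, the rescaled logarithm of the determinant tends to $J(\eta)=\int_{-1}^1|P(x)-\eta|\dd x$. For $P(x)=x$ we get $J(\eta)=1+\eta^2$ near zero, and indeed \eqref{pencil} has no eigenvalues. For $P(x)=x^2$ we get $J(\eta)=\frac23-2\eta+\frac83\eta_+^{3/2}$, and the last term forces eigenvalues.

The principle that zeros accumulate where a limit of logarithms is not analytic is due to Yang and Lee \cite{YL}. Sj\"ostrand \cite{Sj} obtained lower bounds for resonances from analytic singularities of the distribution function of a potential, and our Theorem~\ref{thm:main} is of the same type. For $d=1$ our determinant plays the role of the Wronskian in Christ's work. The passage from exponential solutions to non-analytic ones follows Ole\u{\i}nik and Radkevi\v{c} \cite{OR}.

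Section~\ref{sec:results} states the results and Section~\ref{sec:proofs} proves them. The Kohn Laplacian and Gevrey regularity are treated in Section~\ref{sec:appl}. Appendix~\ref{app} lists the known theorems that we use.

\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the relevant variables, and $a\approx b$ if also $b\lesssim a$. Analytic means real analytic. The ball with centre $x$ and radius $r$ is $B_r(x)$, and $\omega_d$ is the volume of the unit ball in $\R^d$. For a self-adjoint $S$, the number of eigenvalues not exceeding $E$ is $\cN(S,E)$. The Schatten classes are denoted by $\cS_k$. For $v>0$ we put
\[
\kappa_d(v):=\begin{cases} v^{d/2}, & d \text{ odd},\\ v^{d/2}\log v, & d\text{ even},\end{cases}
\qquad\qquad \kappa_d(0):=0 .
\]
Eigenvalues of a holomorphic family in one variable are counted with algebraic multiplicity, see Section~\ref{app:det}.

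\section{Main results}\label{sec:results}

\subsection{Accumulation of eigenvalues}

We begin with a family of Dirichlet realisations
\[
L_h(\tau)=-h^2\Delta+V_h(\cdot,\tau)\quad\text{in } L^2(\Omega)^\ell,\qquad 0<h<h_0\le 1 .
\]

\begin{assumption}\label{asm}
Let $\emptyset\ne\Omega\subset\R^d$ be open, and let $\varrho:\Omega\to[1,\infty)$ be continuous with $\varrho^{-\beta}\in L^1(\Omega)$ for some $\beta>0$. Let $\Theta\subset\C^N$ be an open ball with centre $\tau_0\in\R^N$, and put $\Theta_\R:=\Theta\cap\R^N$. Let $V_h:\Omega\times\Theta\to\C^{\ell\times\ell}$ and $q:\Omega\times\Theta\to\C$ be continuous, and holomorphic in $\tau$. Suppose that the following hold with constants $c_0\in(0,1]$ and $c_1,C_0>0$.
\begin{enumerate}[\upshape (i)]
\item\label{a:coer} \emph{Coercivity}: $\Re V_h+1\ge c_0\varrho$ and $|V_h|\le C_0\varrho$ on $\Omega\times\Theta$.
\item\label{a:lim} \emph{Scalar limit}: for every $\tau\in\Theta$,
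\[
\sup_{x\in\Omega}\varrho(x)^{-1}|V_h(x,\tau)-q(x,\tau)I|\to0,\qquad h\to0 .
\]
\item\label{a:real} \emph{Real parameters}: for $\tau\in\Theta_\R$ the matrix $V_h$ is Hermitian. Moreover, either $V_h\ge0$, or both $V_h\ge-C_0h$ and $L_h(\tau)\ge c_1h^2$.
\end{enumerate}
\end{assumption}

Here $L_h(\tau)$ is defined by its form, which by \ref{a:coer} is closed and sectorial on
\[
\cV:=\{u\in H^1_0(\Omega)^\ell:\ \varrho^{1/2}u\in L^2(\Omega)^\ell\}.
\]
Note that $q\geq0$ for real $\tau$. The set $\Omega_0:=\{x\in\Omega: c_0\varrho(x)\le2\}$ has finite measure, and we define
\begin{equation}\label{J}
J(\tau):=\int_{\Omega_0}\kappa_d(q(x,\tau))\dd x,\qquad \tau\in\Theta_\R .
\end{equation}

\begin{theorem}[Accumulation of eigenvalues]\label{thm:main}
Let Assumption~{\rm\ref{asm}} hold and suppose that $J$ is not analytic at $\tau_0$.
\begin{enumerate}[\upshape (i)]
\item For small $h$ there are $\tau_h\in\Theta$ with $\ker L_h(\tau_h)\ne\{0\}$ and $\tau_h\to\tau_0$ as $h\to0$.
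\item Let $N=1$ and let $\delta>0$ be smaller than the radius of $\Theta$. Then the number $n_h$ of eigenvalues of $L_h(\cdot)$ in $\{|\tau-\tau_0|<\delta\}$ satisfies $n_h\approx h^{-d}$ for small $h$.
\end{enumerate}
\end{theorem}

\subsection{The conjecture of Helffer, Robert and Wang}

A polynomial is elliptic if its homogeneous part of top degree vanishes only at the origin.

\begin{theorem}[Number of nonlinear eigenvalues]\label{thm:HRW}
Let $d\ge1$, and let $P_0$ be a real homogeneous polynomial on $\R^d$ of degree $m\ge2$ such that $\{|P_0|\le1\}$ has finite measure. Let $P$ be real and continuous, and assume that for every $\eps>0$ there is $C_\eps$ with
\begin{equation}\label{P.asm}
|P-P_0|\le\eps|P_0|+C_\eps .
\end{equation}
Then the number $n_P(r)$ of eigenvalues of \eqref{pencil} with $|\la|<r$ satisfies
\[
n_P(r)\approx r^{d+d/m}
\]
for all large $r$. In particular, for every real elliptic polynomial of degree $m\geq 2$ the pencil has infinitely many distinct eigenvalues.
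\end{theorem}

\begin{remark}
The theorem allows non-elliptic polynomials which change sign, such as $x_1x_2(x_1^2+x_2^2)^j$ in $\R^2$ with any $j\ge1$. The example $P(x)=x$ shows that $m\ge2$ is needed.
\end{remark}

\subsection{Analytic hypoellipticity}

Let $U\subset\R^d$ be open, and let $(a_{jk})$ be a real, symmetric, non-negative matrix depending analytically on $x\in U$. We consider $\cL$ from \eqref{tube} on $U\times\R^N$ and set
\[
q(x,\tau):=\sum_{j,k}a_{jk}(x)\tau_j\tau_k,\qquad
Z:=\{(x,\tau)\in U\times(\R^N\setminus\{0\}):\ q(x,\tau)=0\}.
\]
The same formula defines $q$ for complex $\tau$. The characteristic set of $\cL$ is
\[
\Sigma=\{(x,t,\xi,\tau):\ \xi=0,\ (x,\tau)\in Z\}.
\]

The operator is \emph{analytic hypoelliptic} if a distribution $w$ is analytic on every open set on which $\cL w$ is analytic. We call $x_0\in U$ a \emph{singular point} if $\cL w=0$ has an $L^2$ solution near $(x_0,0)$ which is not analytic at $(x_0,0)$. One singular point rules out analytic hypoellipticity. The next result requires nothing of the geometry of $Z$.

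\begin{theorem}[Criterion for singular points]\label{thm:sing}
Let $(x_0,\tau_0)\in Z$. Then $x_0$ is a singular point in each of the following cases.
\begin{enumerate}[\upshape (i)]
\item\label{s:curve} The zero $x_0$ of $q(\cdot,\tau_0)$ is not isolated.
\item\label{s:J} There is a ball $B$ with centre $x_0$ and $\overline B\subset U$ such that $x_0$ is the only zero of $q(\cdot,\tau_0)$ in $\overline B$, and
\begin{equation}\label{JB}
J_B(\tau):=\int_B\kappa_d(q(x,\tau))\dd x
\end{equation}
is not analytic at $\tau_0$.
\end{enumerate}
\end{theorem}

Case \ref{s:curve} is the phenomenon found by Baouendi and Goulaouic \cite{BG}, and it follows from the maximum principle. Case \ref{s:J} rests on Theorem~\ref{thm:main}.

\begin{theorem}[Treves' conjecture on tubes]\label{thm:Treves}
Assume that $Z$ is an analytic submanifold and that $q\approx\dist(\cdot,Z)^2$ near each of its points. Let $\pi:Z\to\R^N$, $\pi(x,\tau):=\tau$. The following are equivalent.
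\begin{enumerate}[\upshape (i)]
\item\label{t:ahe} $\cL$ is analytic hypoelliptic.
\item\label{t:curve} $\Sigma$ contains no Treves curve.
\item\label{t:symp} $\Sigma$ is symplectic.
\item\label{t:pi} $\pi$ is a local diffeomorphism.
\end{enumerate}
Moreover, if ${\rm d}\pi$ is not bijective at $(x_0,\tau_0)$ and $\dim Z\le N$ there, then $x_0$ is a singular point.
\end{theorem}

\begin{example}
The hypothesis holds for $\Delta_x+\sum_kY_k^2$ whenever the real analytic vector fields $Y_k=b_k(x)\cdot\nabla_t$ are linearly independent at every point. In particular, for an analytic map $P:U\to\R^n$, the operator
\[
\Delta_x+\sum_{k=1}^n(\partial_{y_k}-P_k(x)\partial_t)^2
\]
is analytic hypoelliptic if and only if $n=d$ and $\det P'$ has no zeros. For $n=d$ the singular points are exactly the zeros of $\det P'$. If such a zero is isolated, the operator is analytic hypoelliptic over a punctured neighbourhood of it, so results for constant rank do not detect it.
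\end{example}

\section{Proofs and lemmas}\label{sec:proofs}

\subsection{The determinant}

In this and the next subsection Assumption~\ref{asm} holds, and $k>d/2+\beta$ is a fixed integer.

\begin{lemma}[Bound independent of the weight]\label{lem:det}
The resolvent $K_h(\tau):=(L_h(\tau)+1)^{-1}$ is holomorphic on $\Theta$ with values in $\cS_k$. The holomorphic function
\[
D_h(\tau):={\det}_k(I-K_h(\tau))
\]
satisfies $\log|D_h|\le Ch^{-d}$ on $\Theta$. It vanishes at $\tau$ if and only if $\ker L_h(\tau)\ne\{0\}$. For $N=1$ the order of an isolated zero is the multiplicity of the eigenvalue.
\end{lemma}

\begin{proof}
We factorise the resolvent through the form domain, as in the proof of \cite[Thm.~2.9]{GS}. Let $A_h:=-h^2\Delta+\varrho$ with form domain $\cV$. Evaluate the form of $L_h(\tau)+1$ at $A_h^{-1/2}f$ and $A_h^{-1/2}g$. By Assumption~\ref{asm}~\ref{a:coer}, this defines a bounded holomorphic family $Q_h(\tau)$ on $L^2(\Omega)^\ell$ with $\Re Q_h(\tau)\ge c_0$. Hence
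\[
K_h(\tau)=A_h^{-1/2}Q_h(\tau)^{-1}A_h^{-1/2},\qquad \|Q_h(\tau)^{-1}\|\le c_0^{-1}.
\]
H\"older's inequality for Schatten classes and \eqref{GT} give
\[
c_0^k\|K_h(\tau)\|_{\cS_k}^k\le\Tr A_h^{-k}=\frac1{\Gamma(k)}\int_0^\infty s^{k-1}\Tr\e^{-sA_h}\dd s\lesssim h^{-d}\int_\Omega\varrho^{\frac d2-k}\dd x ,
\]
and the last integral is finite. Since $I-K_h=(L_h+1)^{-1}L_h$ on $\cV$ and $\Ran K_h\subset\cV$, the families $I-K_h$ and $L_h$ have the same kernels and Jordan chains. The claims now follow from Section~\ref{app:det}.
\end{proof}

The next lemma is a standard form of Weyl's law. We include the proof because $\Omega$ and the sublevel sets of $\varrho$ may be irregular or unbounded.

\begin{lemma}[Counting functions]\label{lem:Weyl}
Let $W$ be real and continuous with $W+1\approx\varrho$, and let $S_h=-h^2\Delta+W$ be the scalar Dirichlet realisation. Then for every $E\in\R$
\[
\lim_{h\to0}h^d\cN(S_h,E)=\cN_0(W,E):=\frac{\omega_d}{(2\pi)^d}\int_\Omega(E-W)_+^{d/2}\dd x .
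\]
If $W\ge0$, then $\cN(S_h,E)\lesssim h^{-d}E^{d/2}(1+E)^\beta$ for all $E>0$.
\end{lemma}

\begin{proof}
Dirichlet bracketing with finitely many small cubes in $\Omega$ gives $\liminf h^d\cN(S_h,E)\ge\cN_0(W,E)$. Thus $(\cN_0-h^d\cN)_+\to0$ in $L^1(\e^{-E}\dd E)$ by dominated convergence. On the other hand, \eqref{GT} gives
\[
\int_\R\e^{-E}h^d\cN(S_h,E)\dd E=h^d\Tr\e^{-S_h}\le\int_\R\e^{-E}\cN_0(W,E)\dd E .
\]
Hence $h^d\cN\to\cN_0$ in $L^1(\e^{-E}\dd E)$. The functions are monotone and the limit is continuous, so the convergence is also pointwise.

If $W\ge0$, then $\e^{-W/E}\le\e^{1-(W+1)/(1+E)}\lesssim(1+E)^\beta\varrho^{-\beta}$. The last claim follows from $\cN(S_h,E)\le\e\Tr\e^{-S_h/E}$ and \eqref{GT}.
\end{proof}

\begin{proposition}[Unimodular weights]\label{prop:real}
For every $\tau\in\Theta_\R$ we have $D_h(\tau)>0$, and the finite limit
\[
F(\tau):=\lim_{h\to0}h^d\log D_h(\tau)
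\]
exists. There is a constant $c\ne0$ such that $F-cJ$ extends holomorphically to $\Theta$. In particular, $F$ is continuous.
\end{proposition}

\begin{proof}
Fix $\tau\in\Theta_\R$ and write $\cN_h(E):=\cN(L_h(\tau),E)$. With $W:=(c_0\varrho-1)_+$ we have $V_h+C_0h\ge W$. By Lemma~\ref{lem:Weyl},
\begin{equation}\label{N.bound}
\cN_h(E)\lesssim h^{-d}(E+h)^{d/2}(1+E)^\beta,\qquad E>0 .
\end{equation}
If $V_h\ge0$, then $V_h\ge W$, and the same lemma gives $\cN_h(c_1h^2)<1$ for small $c_1>0$. So $L_h(\tau)\ge c_1h^2$ in both cases of Assumption~\ref{asm}~\ref{a:real}.

For $0<\eps<c_0$ and small $h$ we have $q-\eps\varrho\le V_h\le q+\eps\varrho$. Applying Lemma~\ref{lem:Weyl} and letting $\eps\to0$, we get
\begin{equation}\label{N.lim}
h^d\cN_h(E)\to\ell\,\cN_0(q(\cdot,\tau),E).
\end{equation}

An eigenvalue $E>0$ of $L_h(\tau)$ contributes to $\log D_h(\tau)$ the term
\[
g(E)=\log(1-z)+\sum_{j=1}^{k-1}\frac{z^j}j,\qquad z=\frac1{1+E}.
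\]
We have $g(\infty)=0$ and $g'(E)=E^{-1}(1+E)^{-k}$. Therefore
\[
\log D_h(\tau)=-\int_{c_1h^2}^\infty\frac{\cN_h(E)}{E(1+E)^k}\dd E .
\]
By \eqref{N.bound}, the part $E<h$ contributes $O(h^{-d/2}|\log h|)=o(h^{-d})$. On $E>h$ we use \eqref{N.bound}, \eqref{N.lim} and dominated convergence. This yields
\[
F(\tau)=-\frac{\ell\,\omega_d}{(2\pi)^d}\int_\Omega G(q(x,\tau))\dd x,\qquad
G(v):=\int_0^\infty\frac{s^{d/2}\dd s}{(s+v)(1+s+v)^k}.
\]

The function $G$ is continuous on $[0,\infty)$. It is holomorphic for $\Re v>0$, with $|G(v)|\lesssim(\Re v)^{d/2-k}$. On $(\Omega\setminus\Omega_0)\times\Theta$ we have $\Re q\ge c_0\varrho/2$. Hence the integral over $\Omega\setminus\Omega_0$ is holomorphic on $\Theta$.

For the integral over $\Omega_0$ we use the identity
\[
\frac1{E(1+E)^k}=\frac1E-\sum_{j=1}^k\frac1{(1+E)^j}.
\]
After $M>d/2$ differentiations in $v$, each term can be integrated separately in $s$. Thus
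\[
G^{(M)}(v)=\gamma_0v^{\frac d2-M}+\sum_{j=1}^k\gamma_j(1+v)^{\frac d2+1-j-M},\qquad\gamma_0\ne0 .
\]
Also $\kappa_d^{(M)}(v)$ is a non-zero multiple of $v^{d/2-M}$. So $G=c'\kappa_d+G_0$, where $c'\neq0$ and $G_0$ is holomorphic for $\Re v>-1$. On $\Omega_0\times\Theta$ the values of $q$ lie in a compact subset of this half-plane. Hence $\int_{\Omega_0}G_0(q)\dd x$ is holomorphic on $\Theta$.
\end{proof}

\subsection{Accumulation of eigenvalues}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
By Proposition~\ref{prop:real}, $F$ is not analytic at $\tau_0$. Let $\Theta_\delta:=\{|\tau-\tau_0|<\delta\}$, with $\delta$ smaller than the radius of $\Theta$.

(i) It suffices to show that, for every such $\delta$, the function $D_h$ has a zero in $\Theta_\delta$ for all small $h$. Suppose that this fails along a sequence $h\to0$. Then the functions $h^d\log|D_h|$ are harmonic on $\Theta_\delta\subset\R^{2N}$. They are uniformly bounded above by Lemma~\ref{lem:det}, and they converge at $\tau_0$. By Harnack's inequality a subsequence converges locally uniformly to a harmonic function. This function is analytic and equals $F$ at real points, a contradiction.

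(ii) The upper bound follows from Jensen's formula in a slightly larger disc, since $\log|D_h|\le Ch^{-d}$ and $\log D_h(\tau_0)\ge-Ch^{-d}$.

For the lower bound suppose that $h^dn_h\to0$ along a sequence. After an affine change of variable, $\Theta_\delta$ is the unit disc. Let $b_h$ be the Blaschke product of the $n_h$ zeros of $D_h$ in this disc. Then $f_h:=h^d\log|D_h/b_h|$ is harmonic. It is uniformly bounded above by the maximum principle, and $f_h(0)\ge h^d\log D_h(0)\geq -C$. So a subsequence converges locally uniformly to a harmonic function $f$.

At $s\in(-1,1)$, the modulus of the Blaschke factor with zero $a$ lies between $|s-a|/2$ and $1$. Hence
\[
h^d\int_{-1}^1\big|\log|b_h(s)|\big|\dd s\lesssim h^dn_h\to0 .
\]
It follows that $f=F$ almost everywhere on $(-1,1)$, and by continuity everywhere. This again contradicts the non-analyticity of $F$.
\end{proof}

\subsection{Polynomial pencils}

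\begin{proof}[Proof of Theorem~{\rm\ref{thm:HRW}}]
For large $r$ put
\[
h:=r^{-1-1/m},\qquad P_h(x):=r^{-1}P(r^{1/m}x).
\]
A dilation transforms $r^{-2}L_P(r\tau)$ into $L_h(\tau)=-h^2\Delta+(P_h-\tau)^2$. We check Assumption~\ref{asm} with
\[
\Omega=\R^d,\qquad \Theta=\{|\tau|<\tfrac12\},\qquad\varrho=1+P_0^2,\qquad q=(P_0-\tau)^2 .
\]

By homogeneity, the image of Lebesgue measure under $P_0$ has the density
\begin{equation}\label{density}
\mu(p)=v_\pm|p|^{\frac dm-1}\quad\text{for }\pm p>0,
\end{equation}
where $v_\pm\in[0,\infty)$ are not both zero. Thus $\varrho^{-\beta}\in L^1$ for $\beta>d/(2m)$. From \eqref{P.asm} we get $|P_h-P_0|\le\eps|P_0|+C_\eps/r$, so $\varrho^{-1/2}(P_h-P_0)\to0$ uniformly. This gives \ref{a:lim} and the upper bound in \ref{a:coer}. For small $h$ it also gives
\[
\Re(P_h-\tau)^2+1\ge\tfrac12P_h^2-|\tau|^2+1\ge\tfrac18\varrho .
\]
Condition \ref{a:real} is clear. With $c_0=1/8$ we obtain
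\[
J(\tau)=\int_\R\kappa_d((\tau-p)^2)\mu_0(p)\dd p,\qquad\mu_0:=\mu\mathbf 1_{\{p^2\le15\}}.
\]

The density \eqref{density} is not smooth at zero. This is evident if one of $v_\pm$ vanishes or if $d<m$. The remaining case cannot occur. Indeed, in that case $d\ge m\ge2$ and $P_0$ changes sign on the unit sphere. It then has a zero on each arc joining the two open sets $\{\pm P_0>0\}$, so $|P_0|^{-1}$ is not integrable on the sphere. But the measure of $\{|P_0|\le1\}$ equals $d^{-1}\int_{\mathbb S^{d-1}}|P_0|^{-d/m}$, which would be infinite.

The distributional derivative of $\kappa_d(\tau^2)$ of order $d+1$ is $2\,d!\,\delta_0$ for odd $d$, and $2\,d!\operatorname{p.v.}(1/\tau)$ for even $d$. So $J^{(d+1)}$ is a non-zero multiple of $\mu_0$ or of its Hilbert transform. The Hilbert transform is pseudolocal and is its own inverse up to sign. Hence $J$ is not smooth near zero in either case.

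Theorem~\ref{thm:main}~(ii) with $\delta=1/4$ now gives $n_P(r/4)\approx h^{-d}=r^{d+d/m}$. All multiplicities are finite, so there are infinitely many distinct eigenvalues. An elliptic polynomial satisfies the hypotheses, with $P_0$ its part of top degree.
\end{proof}

\subsection{Non-analytic solutions}

The following lemma holds for any system $\cL$ with smooth coefficients on $U\times\R^N$.

\begin{lemma}[Exponential solutions]\label{lem:Baire}
Let $B$ be a ball with centre $x_0$ and $\overline B\subset U$. Let $\tau_h\in\C^N$ tend to $\tau_0\in\R^N\setminus\{0\}$, and let $0\ne u_h\in L^2(B)^\ell$ satisfy $\cL(\e^{\ii\tau_h\cdot t/h}u_h)=0$. Suppose that for every small $\eps>0$
\begin{equation}\label{subexp}
h\log\frac{\|u_h\|_{L^2(B_\eps(x_0))}}{\|u_h\|_{L^2(B)}}\to0,\qquad h\to0 .
\end{equation}
Then $x_0$ is a singular point.
\end{lemma}

\begin{proof}
Let $O:=B\times\{|t|<1\}$ and $O_\eps:=B_\eps(x_0)\times\{|t|<\eps\}$. Suppose that every element of the Hilbert space $\mathcal K:=\{w\in L^2(O)^\ell:\cL w=0\}$ is analytic at $(x_0,0)$. Then $\mathcal K$ is the union, over large $j\in\N$, of the closed, convex and symmetric sets
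\[
\big\{w\in\mathcal K:\ \|\partial_t^\alpha w\|_{L^2(O_{1/j})}\le j^{|\alpha|+1}|\alpha|!\ \text{ for all }\alpha\big\}.
\]
By Baire's theorem one of them contains a neighbourhood of zero. So there are $\eps, C>0$ with
\[
\|\partial_t^\alpha w\|_{L^2(O_\eps)}\le C\eps^{-|\alpha|}|\alpha|!\,\|w\|_{L^2(O)},\qquad w\in\mathcal K .
\]

We may assume that the first component of $\tau_h$ has modulus at least $c>0$. Apply the estimate to $w=\e^{\ii\tau_h\cdot t/h}u_h$ and $\partial_{t_1}^n$, multiply by $(\eps/2)^n/n!$, and sum over $n$. This gives
\[
\e^{c\eps/(2h)}\|u_h\|_{L^2(B_\eps(x_0))}\lesssim\e^{2|\Im\tau_h|/h}\|u_h\|_{L^2(B)} .
\]
Since $\Im\tau_h\to0$, this contradicts \eqref{subexp}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:sing}}]
Both cases use the conjugation formula
\[
-h^2\e^{-\ii\tau\cdot t/h}\cL\big(\e^{\ii\tau\cdot t/h}u(x)\big)=(-h^2\Delta+q(x,\tau))u(x).
\]

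\ref{s:curve} Write $q_0:=q(\cdot,\tau_0)$. The curve selection lemma \cite{Loj} gives an analytic arc $\gamma\subset U$ in the zero set of $q_0$, joining a point $x_1\ne x_0$ to $x_0$. Choose a ball $B$ with centre $x_0$ such that $\overline B\subset U\setminus\{x_1\}$. Let $u_h$ solve $(-h^2\Delta+q_0)u_h=0$ in $B$ with $u_h=1$ on $\partial B$, and extend it by $1$. Then $0\le u_h\le1$.

Put $r:=h^{1/2}$. Since $q_0\ge0$ vanishes on $\gamma$, there is $K>0$ such that $q_0\le Kh$ on $B_{3r}(z)$ for all $z\in\gamma$ and small $h$. Let $b$ solve $\Delta b=Kb$ on $\{1<|x|<3\}$, with values $1$ on the inner and $0$ on the outer sphere. Then $0\le b\le1$ and $c:=\min_{1\le|x|\le2}b>0$.

Suppose that $z\in\gamma$ and $u_h\ge a$ on $B_r(z)$, where $0<a\le1$. The function $a\,b((\cdot-z)/r)$ is a subsolution on $B\cap\{r<|x-z|<3r\}$, and it does not exceed $u_h$ on the boundary of this set. By the maximum principle, $u_h\ge ca$ on $B_{2r}(z)$.

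We start at $x_1$ with $a=1$ and reach $x_0$ after $O(1/r)$ steps of length at most $r$ along $\gamma$. Thus $u_h\ge\exp(-Ch^{-1/2})$ on $B_r(x_0)$. So \eqref{subexp} holds, and Lemma~\ref{lem:Baire} applies with $\tau_h=\tau_0$.

\ref{s:J} Assumption~\ref{asm} holds with $\Omega=B$, $\varrho=1$, $V_h=q$, $c_0=1/2$ and a small ball $\Theta$. Here $J=J_B$. Theorem~\ref{thm:main} gives $\tau_h\to\tau_0$ and normalised $u_h\in\ker L_h(\tau_h)$. Taking the real part of the form, we get
\[
\int_B\Re\langle V_h(x,\tau_h)u_h,u_h\rangle\dd x\le0 .
\]
Since $V_h(\cdot,\tau_h)\to q(\cdot,\tau_0)$ uniformly on $B$, it follows that
\begin{equation}\label{conc}
\int_Bq(x,\tau_0)|u_h|^2\dd x\to0 .
\end{equation}
The only zero of $q(\cdot,\tau_0)$ in $\overline B$ is $x_0$, so $\|u_h\|_{L^2(B_\eps(x_0))}\to1$ for every small $\eps$. Lemma~\ref{lem:Baire} applies.
\end{proof}

\subsection{Singularities at non-symplectic points}

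Below, $S^\sigma$ denotes the class of symbols with $|\partial^\alpha a(\zeta)|\le C_\alpha(1+|\zeta|)^{\sigma-|\alpha|}$. In the next lemma $q$ need not be quadratic in $\tau$.

\begin{lemma}[Non-smoothness of $J_B$]\label{lem:J}
Let $q\ge0$ be analytic near $z_0=(x_0,\tau_0)\in\R^d\times\R^N$. Suppose that its zero set $Z$ is a manifold through $z_0$, that $\dim Z\le N$, and that $q\approx\dist(\cdot,Z)^2$. Suppose further that $x_0$ is an isolated zero of $q(\cdot,\tau_0)$, and that ${\rm d}\pi:T_{z_0}Z\to\R^N$ is not surjective. Then, for every small ball $B$ with centre $x_0$, the function $J_B$ in \eqref{JB} is not smooth in any neighbourhood of $\tau_0$.
\end{lemma}

\begin{proof}
We take $z_0=0$ and assume that $J_B$ is smooth near zero.

(a) \emph{Coordinates.} After rotations write $x=(x',x'')$ and $\tau=(\eta,\sigma)$, where the $x''$-space is $\ker{\rm d}\pi$ and the $\sigma$-space is $\Ran{\rm d}\pi$. Let $x''\in\R^{n_0}$ and $\eta\in\R^n$. Since $\dim Z=n_0+N-n$, we have
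\[
n\ge1,\qquad n_0\le n .
\]
Near zero, $Z$ is a graph over $(x'',\sigma)$. From now on we set $\sigma=0$. The zeros of $q$ are then given by $x'=X(x'')$, $\eta=Y(x'')$, with smooth $X$ and $Y$. The $x''$-space is tangent to $Z$, so
\begin{equation}\label{Y}
|Y(x'')|\lesssim|x''|^2 .
\end{equation}
Put $y:=(x'-X(x''),\,\eta-Y(x''))\in\R^\nu$. Then $q=\langle H(x'',y)y,y\rangle$ with a smooth positive definite matrix $H$. If $n_0=0$, integration in $x''$ means evaluation at the single point.

Let $\chi\in C_0^\infty(\R^\nu)$ have small support and equal $1$ near zero. For small $\delta>0$ define
\[
u(x'',y):=\chi(y)\kappa_d(q),\qquad J_\delta(\eta):=\int_{|x''|<\delta}\int u(x'',y)\dd x'\dd x''.
\]
The integrands of $J_B$ and $J_\delta$ agree near $(x,\eta)=0$. Elsewhere on $\overline B$, the function $q$ is bounded away from zero for small $\eta$. Hence $J_B-J_\delta$ is smooth near $\eta=0$, and so is the compactly supported function $J_\delta$.

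(b) \emph{Fourier transform.} Let $H_0:=H(x'',0)$. By Taylor's formula,
\[
u=\chi(y)\kappa_d(\langle H_0y,y\rangle)+u_1,\qquad|\partial_y^\alpha u_1|\le C_\alpha|y|^{d+\frac12-|\alpha|},
\]
and $\partial_{x''}u_1$ satisfies the same bounds. By a dyadic decomposition in $y$, the Fourier transforms of $u_1$ and $\partial_{x''}u_1$ in $y$ are bounded in $S^{-d-\nu-1/2}$.

The function $\kappa_d(|y|^2)$ is radial, homogeneous of degree $d$ modulo polynomials, and not a polynomial. So its Fourier transform is a non-zero multiple of $|\zeta|^{-d-\nu}$ for $\zeta\neq0$. The cut-off $\chi$ changes this by a rapidly decreasing term for $|\zeta|\ge1$. Consequently $\widehat u(x'',\cdot)$ and $\partial_{x''}\widehat u(x'',\cdot)$ are bounded in $S^{-d-\nu}$, and $|\widehat u(0,\zeta)|\approx|\zeta|^{-d-\nu}$ for large $\zeta$. Moreover,
\[
\widehat{J_\delta}(s)=\int_{|x''|<\delta}\e^{-\ii s\cdot Y(x'')}\,\widehat u(x'',(0,s))\dd x'',\qquad s\in\R^n .
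\]

Let $\theta\in C_0^\infty(\R^n)$ equal $1$ on a large ball, and put
\[
b(s):=\frac{1-\theta(s)}{\widehat u(0,(0,s))}\in S^{d+\nu}.
\]
Then $b(s)\widehat u(x'',(0,s))=1-\theta(s)+a(x'',s)$, where every $S^0$ seminorm of $a(x'',\cdot)$ is $O(|x''|)$.

(c) \emph{A volume estimate.} By pseudolocality, the tempered distribution $b(D)J_\delta$ is smooth near zero. Its Gaussian means at zero therefore converge, and
\[
I(r):=\int_{\R^n}\e^{-r^2|s|^2}b(s)\widehat{J_\delta}(s)\dd s
\]
is bounded for $0<r\le1$. The usual kernel bound for symbols of order zero, combined with the trivial bound, gives
\[
\Big|\int_{\R^n}\e^{-\ii s\cdot p-r^2|s|^2}a(x'',s)\dd s\Big|\le C|x''|(r+|p|)^{-n}.
\]
The term containing $\theta$ contributes a bounded amount to $I(r)$, and the term $1$ gives a Gaussian. Thus
\begin{equation}\label{gauss}
r^{-n}\int_{|x''|<\delta}\e^{-|Y|^2/(4r^2)}\dd x''\le C_\delta+C\delta\int_{|x''|<\delta}(r+|Y|)^{-n}\dd x'',
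\end{equation}
where $C$ does not depend on $\delta$. Define the finite quantities
\[
M(r):=r^{-n}\big|\{|x''|<\delta:\ |Y(x'')|\le r\}\big|,\qquad S(r):=\sum_{j\ge0}M(2^jr).
\]
Splitting the last integral in \eqref{gauss} according to the dyadic size of $|Y|$, we obtain, with new constants,
\[
S(r)-S(2r)=M(r)\le C_\delta+C\delta S(r),\qquad0<r\le1 .
\]
Fix $\delta$ so small that $1-C\delta\ge2^{-1/4}$. Iteration gives $S(r)=O(r^{-1/4})$ as $r\to0$. But \eqref{Y} gives $M(r)\gtrsim r^{n_0/2-n}\ge r^{-1/2}$ for small $r$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Treves}}]
The restriction of the symplectic form to $\Sigma$ is ${\rm d}\tau\wedge{\rm d}t$. Its radical consists of the vectors $(\dot x,\dot t,0,0)$ with $(\dot x,0)\in\ker{\rm d}\pi$ and $\dot t\perp\Ran{\rm d}\pi$. So \ref{t:symp} and \ref{t:pi} are equivalent, and they imply \ref{t:curve}. They imply \ref{t:ahe} by Theorem~\ref{thm:TT}, because the subprincipal symbol of $\cL$ vanishes.

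Suppose now that ${\rm d}\pi$ is not bijective at $(x_0,\tau_0)$. If it is not surjective, take $0\ne\theta\perp\Ran{\rm d}\pi$. Then $s\mapsto(x_0,s\theta,0,\tau_0)$ is a Treves curve. If it is surjective, the fibre of $\pi$ is locally a manifold of positive dimension. Any regular curve in it, with $t$ fixed, is a Treves curve. So \ref{t:curve} fails.

It remains to find a singular point. If $\dim Z>N$ at $(x_0,\tau_0)$, we pass to a nearby point at which the rank of ${\rm d}\pi$ is locally constant. The fibre through that point has positive dimension, and Theorem~\ref{thm:sing}~\ref{s:curve} applies there. If $\dim Z\le N$, then ${\rm d}\pi$ is not surjective at $(x_0,\tau_0)$. Either Theorem~\ref{thm:sing}~\ref{s:curve} applies at $x_0$, or $x_0$ is an isolated zero of $q(\cdot,\tau_0)$. In the latter case $x_0$ is singular by Lemma~\ref{lem:J} and Theorem~\ref{thm:sing}~\ref{s:J}.
\end{proof}

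\section{Applications and examples}\label{sec:appl}

\subsection{The Kohn Laplacian on convex tubes}

Let $\phi$ be analytic and convex on a convex open set $U\subset\R^d$. Consider the pseudoconvex hypersurface
\[
\mathcal M=\{(z,z_{d+1})\in\C^{d+1}:\ \Re z\in U,\ \Im z_{d+1}=\phi(\Re z)\}
\]
with coordinates $z=x+\ii y$ and $t=\Re z_{d+1}$. Up to a constant factor,
\[
\bar\partial_b=\sum_je_j\big(\partial_{x_j}+\ii\partial_{y_j}-\ii(\partial_j\phi)\partial_t\big),\qquad e_j:={\rm d}\bar z_j\wedge\,\cdot\ .
\]
We use Lebesgue measure, declare the ${\rm d}\bar z_j$ orthonormal, and put $\Box_b:=\bar\partial_b\bar\partial_b^*+\bar\partial_b^*\bar\partial_b$. Analytic singularities of the Szeg\H{o} kernel on weakly pseudoconvex tubes were found by Christ and Geller \cite{CG}; see also \cite{FH}. The next result concerns all intermediate form degrees.

\begin{proposition}
Let $1\le p\le d-1$, and suppose that the graph of $\phi$ contains no line segment. Then $\Box_b$ is analytic hypoelliptic on $(0,p)$-forms if and only if $\mathcal M$ is strictly pseudoconvex. Every zero of $\det\phi''$ is a singular point.
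\end{proposition}

\begin{proof}
Sufficiency follows from Theorem~\ref{thm:TT}. Let $\det\phi''(x_0)=0$, put $\eta_0:=\nabla\phi(x_0)$, and let $B=B_R(x_0)$ be small. Conjugation of $h^2\Box_b$ by $\e^{\ii(t+\eta\cdot y)/h}$ gives, on forms depending only on $x$, the Witten Laplacian
\[
L_h(\eta)=-h^2\Delta+q(x,\eta)+h\Big(2\sum_{j,k}(\partial_j\partial_k\phi)e_je_k^*-\Delta\phi\Big),\qquad q:=\sum_j(\partial_j\phi-\eta_j)^2 .
\]
Take $\Omega=B$, $\varrho=1$, a small ball $\Theta$ around $\eta_0$, and small $h$. All parts of Assumption~\ref{asm} are immediate, except for the bound $L_h(\eta)\ge c_1h^2$ for real $\eta$.

We prove this bound with the additional Gaussian weight of H\"ormander \cite{Ho}. For a real function $f$ put $T_j:=h\partial_j+\partial_jf$ and $\cD_f:=\sum_j(e_jT_j+e_j^*T_j^*)$. For $u\in H^1_0(B)$,
\[
\|\cD_fu\|^2=\sum_j\|T_ju\|^2+2h\sum_{j,k}\langle(\partial_j\partial_kf)e_k^*u,e_j^*u\rangle .
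\]
For $f=\phi-\eta\cdot x$ this is the form of $L_h(\eta)$. Let $\tilde f:=f+h\eps|x-x_0|^2/2$. By convexity, $\|\cD_{\tilde f}u\|^2\ge2\eps ph^2\|u\|^2$. Also $\|(\cD_{\tilde f}-\cD_f)u\|\le h\eps R\|u\|$. With $\eps=p/(2R^2)$ we get $\|\cD_fu\|\ge\frac{ph}{2R}\|u\|$, as required.

If $\nabla\phi(x)=\eta_0$, then $\phi$ is affine on the segment from $x$ to $x_0$. So $x_0$ is the only zero of $q(\cdot,\eta_0)$. The zero set of $q$ is the graph of $\nabla\phi$, and Lemma~\ref{lem:J} shows that $J_B$ is not analytic at $\eta_0$. Theorem~\ref{thm:main} gives $\eta_h\to\eta_0$ and normalised $u_h\in\ker L_h(\eta_h)$. These satisfy \eqref{conc}, by the same argument as before. Lemma~\ref{lem:Baire} with $\tau_h=(\eta_h,1)$ finishes the proof.
\end{proof}

\subsection{Gevrey regularity}

The operator \eqref{model} with a polynomial $P$ of degree $m$ satisfies H\"ormander's condition with brackets of length at most $m+1$. It is therefore hypoelliptic in the Gevrey classes $G^s$ with $s>m+1$, see \cite{DZ}. This threshold is sharp in every dimension.

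\begin{proposition}
Let $P$ be a real, homogeneous, elliptic polynomial of degree $m\ge2$. Then \eqref{model} has a smooth null solution near the origin which is not of class $G^s$ there for any $s<m+1$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:HRW} there are $\la$ and $u\ne0$ with $L_P(\la)u=0$. We have $\exp(\eps|x|^{m+1})u\in L^2(\R^d)$ for small $\eps>0$. This is an Agmon estimate, and it also follows from \cite[Thm.~2.11]{GS} with $V=(P-\la)^2+|\la|^2$. By elliptic regularity, $u$ is an analytic Schwartz function. Choose $\alpha$ with $\partial^\alpha u(0)\ne0$. As in \cite{HH,Christ91}, put
\[
w(x,y,t):=\int_0^\infty\exp\big(\ii\rho^{m+1}t+\ii\la\rho y-\rho\big)\,u(\rho x)\dd\rho,\qquad|y\Im\la|<1 .
\]
This is a smooth null solution of \eqref{model}. Moreover,
\[
|\partial_t^j\partial_x^\alpha w(0)|=|\partial^\alpha u(0)|\,\big((m+1)j+|\alpha|\big)!,
\]
which is not $O(C^j(j!)^s)$ for any $C$ when $s<m+1$.
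\end{proof}

\appendix

\section{Known results used}\label{app}

\subsection{Regularised determinants}\label{app:det}

For $K\in\cS_k$ with eigenvalues $z_i$, let
\[
{\det}_k(I-K):=\prod_i(1-z_i)\exp\Big(\sum_{j=1}^{k-1}\frac{z_i^j}j\Big).
\]

\begin{theorem}[{\cite[Ch.~9]{SimonTI}}]
The determinant vanishes if and only if $1$ is an eigenvalue of $K$, and $\log|{\det}_k(I-K)|\le C_k\|K\|_{\cS_k}^k$. If $K(\cdot)$ is holomorphic with values in $\cS_k$, then ${\det}_k(I-K(\cdot))$ is holomorphic. In one variable its logarithmic derivative is $-\Tr\big((I-K)^{-1}K^{k-1}K'\big)$.
\end{theorem}

The algebraic multiplicity of an isolated eigenvalue of $I-K(\cdot)$ is the total length of a canonical system of Jordan chains. By \cite{GoS}, it equals the trace of the residue of $-(I-K)^{-1}K'$. This function differs from $-(I-K)^{-1}K^{k-1}K'$ by a holomorphic one. Hence the multiplicity is the order of the zero of the determinant.

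\subsection{The Golden--Thompson--Symanzik inequality}

Let $W$ be continuous and bounded below on an open set $\Omega\subset\R^d$. The scalar Dirichlet realisation satisfies
\begin{equation}\label{GT}
\Tr\e^{-s(-h^2\Delta+W)}\le(4\pi sh^2)^{-d/2}\int_\Omega\e^{-sW}\dd x,\qquad s>0 .
\end{equation}
This follows from the Feynman--Kac formula and Jensen's inequality, with $W=+\infty$ outside $\Omega$; see \cite[Sec.~9]{SimonFI}.

\subsection{Symplectic characteristics}

\begin{theorem}[\cite{Treves,Tartakoff,Met81}]\label{thm:TT}
Consider a second order system with analytic coefficients whose principal symbol is scalar, of one sign, and vanishes exactly to second order on a symplectic analytic manifold. If the system is hypoelliptic with loss of one derivative, then it is analytic hypoelliptic.
\end{theorem}

Under the stated conditions on the principal symbol, the loss of one derivative holds for scalar operators with vanishing subprincipal symbol \cite{BdM}. All hypotheses hold for $\Box_b$ on $(0,p)$-forms, $1\le p\le d-1$, on a strictly pseudoconvex analytic hypersurface in $\C^{d+1}$ with an analytic metric \cite{FK}.

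\end{document}
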